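\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\hh}{\widehat h}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ev}{ev}

\title{Sieving on abelian varieties and Brauer groups}
\author{Claude}
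\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Serre's theorem on the scarcity of soluble conics to families parametrised by a simple abelian variety of dimension at least two and large Mordell--Weil rank. We determine exactly when a Brauer class vanishes on a coset of finite index. For abelian varieties with complex multiplication, and for many superelliptic Jacobians, we show that such cosets account for all but $0\%$ of its zeros. The main tool is a bound for Teichm\"uller points on a divisor modulo $p^2$. We also answer two questions of Bhakta, Loughran, Rydin Myerson and Nakahara.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Sums of two squares}
The sums of two squares have density zero in $\Z$. Bhakta, Loughran, Rydin Myerson and Nakahara \cite{BLRN} found a counterpart for elliptic curves over $\Q$: if $P$ has infinite order and lies in the identity component of $E(\R)$, then $y(nP)$ is rarely a sum of two squares. As they point out, their sieve does not apply to groups of rank greater than one. In this paper we sieve the whole Mordell--Weil group of an abelian variety of higher dimension.

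Throughout, $k$ is a number field and $A$ is a \emph{geometrically simple abelian variety over $k$ of dimension $g\geq2$}. We write $r$ for the rank of $A(k)$ and $\hh$ for the canonical height of a symmetric ample line bundle. There are $\asymp B^{r/2}$ points of height at most $B$. We call $T\subset A(k)$ \emph{sparse} if there is $\omega>0$ with
\[
\#\{P\in T:\hh(P)\leq B\}\ll B^{r/2}/(\log B)^{\omega}.
\]

\begin{theorem}\label{thm:norm}
Assume that $r\geq 2^{10}g^3$ and that one of the following holds.
\begin{enumerate}
\item[(a)] $A$ has complex multiplication over $k$.
\item[(b)] $A$ is the Jacobian of $y^\ell=F(x)$, where $\ell\geq11$ is prime, $\mu_\ell\subset k$, and $F$ is separable of degree prime to $\ell$.
\end{enumerate}
Let $f\in k(A)$ have a simple zero or pole along a normal prime divisor, and let $L\neq k$ be a finite extension of $k$. Then
\[
\{P\in A(k): f(P)\text{ is a norm from }L\}
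\]
is sparse. In particular, if $\sqrt{-1}\notin k$ then $f(P)$ is a sum of two squares for $0\%$ of $P\in A(k)$.
\end{theorem}

The rank condition holds over every sufficiently large number field \cite{FJ}. In case (b), the Jacobian is geometrically simple whenever $\deg F\geq5$ and $F$ has symmetric Galois group \cite{Zar}.

\subsection{Conic bundles}
Serre \cite{Ser} proved that a conic bundle over projective space with a non-split fibre in codimension one has $0\%$ of its fibres soluble. Loughran and Smeets \cite{LS} extended this to other fibrations. Over an abelian variety the same statement cannot be expected, since a non-split fibre may become split on one of the \'etale covers
\[
\phi_{m,Q}\colon A\to A,\qquad x\mapsto mx+Q\qquad(m\geq1,\ Q\in A(k)).
\]
For elliptic curves this was observed in \cite{BN,BLRN}. We show that nothing else can go wrong.

\begin{theorem}\label{thm:conic}
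Let $A$ be as in Theorem~\ref{thm:norm}. Let $X$ be smooth and let $\pi\colon X\to A$ be a proper morphism whose generic fibre is a smooth conic. Exactly one of the following holds.
\begin{enumerate}
\item The pull-back of $X$ along some $\phi_{m,Q}$ has a rational point and has split fibres in codimension one. In this case $\pi(X(k))$ has a density in $A(k)$, which is a positive rational number.
\item The set $\pi(X(k))$ is sparse.
\end{enumerate}
\end{theorem}

\subsection{Generalisation to Brauer groups}
For $b\in\Br k(A)$, let $A(k)_b$ be the set of rational points at which $b$ is defined and vanishes. By a \emph{coset} we always mean a coset of a subgroup of finite index. A subset of $A(k)$ is \emph{nowhere dense} if every coset contains a coset disjoint from it.

Conditions (a) and (b) serve only to verify one property, that of having \emph{few twins}. It says that the kernels of reduction of $A(k)$ at two different primes are seldom nearly equal (Definition~\ref{def:twins}). Our main theorem is the following.

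\begin{theorem}\label{thm:Brauer}
Assume that $r\geq6g^2$ and let $b\in\Br k(A)$. There exists $m\geq1$ such that, for every $Q\in A(k)$, the set $T=A(k)_b\cap(Q+mA(k))$ is described as follows.
\begin{enumerate}
\item If $\phi_{m,Q}^*b$ is unramified, then $T$ differs by a finite set from a finite (possibly empty) union of cosets.
\item If $\phi_{m,Q}^*b$ is ramified, then $T$ is nowhere dense. If moreover $A$ has few twins and $r\geq2^{10}g^3$, then $T$ is sparse.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:twins}
In cases \textup{(a)} and \textup{(b)} of Theorem~\ref{thm:norm}, $A$ has few twins.
\end{theorem}

Thus, for \emph{every} $A$ with $r\geq6g^2$, a Brauer class vanishes on all but finitely many points of some coset if and only if one of its pull-backs $\phi_{m,Q}^*b$ is unramified and vanishes at a rational point. This is a version for Brauer groups of the Hilbert irreducibility theorem of Corvaja, Demeio, Javanpeykar, Lombardo and Zannier \cite{CDJLZ}, which concerns ramified covers and needs no hypothesis on the rank beyond Zariski density.

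The closest earlier results concern elliptic curves. Berg and Nakahara \cite{BN} gave conic bundles whose soluble fibres contain no coset. The density bound \cite[Thm.~1.6]{BLRN} is for a cyclic group over $\Q$. It requires ramification at a point of that group, and a congruence condition on an elliptic divisibility sequence. In Theorem~\ref{thm:Brauer} the number field and the Brauer class are arbitrary.

The method also applies to general fibrations. Following \cite{LSS}, a fibre is \emph{pseudo-split} if each element of the absolute Galois group of its ground field fixes a geometric component of multiplicity one.

\begin{theorem}\label{thm:fibration}
Assume that $r\geq6g^2$. Let $X$ be smooth and let $\pi\colon X\to A$ be proper with geometrically integral generic fibre. There exists $m\geq1$ with the following property. If the pull-back of $\pi$ along $\phi_{m,Q}$ has a fibre in codimension one which is not pseudo-split, then
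\[
\{P\in Q+mA(k):\pi^{-1}(P)\text{ is everywhere locally soluble}\}
\]
is nowhere dense. It is sparse if $A$ has few twins and $r\geq2^{10}g^3$.
\end{theorem}

We expect every $A$ as above to have few twins, but we cannot prove this. We make no claim that the rank bounds or our exponent $\omega$ are optimal.

\subsection{Proof ingredients}
A fibre is insoluble at $p$ when the point meets the ramification divisor transversally modulo $p$, with a suitable Frobenius element. Three things are needed to sieve with this condition.

First, $A(k)$ must meet the divisor modulo $p$ as often as expected. An interpolation determinant shows that $A(k)$ usually has small index in $A(\F_p)$. The resulting character sums are estimated using the generic vanishing theorem of Kr\"amer and Weissauer \cite{KW}.

Secondly, the intersections must be transversal. On an elliptic curve this is a question about non-Wieferich primes, and is the central difficulty in \cite{BLRN}. Even for $2\in\Q^\times$, the existence of infinitely many such primes was proved only very recently \cite{Bac}. Our main observation is that the difficulty can be avoided when $g\geq2$. At a Wieferich prime, $A(k)$ maps into a subgroup of $A(\Z/p^2\Z)$ which lifts $A(\F_p)$ isomorphically. We prove that any such subgroup has only $O(p^{g-4/3})$ points on a given divisor (Proposition~\ref{prop:Teich}). The case of the curve $x+y=1$ in $\mathbb G_m^2$ is, in essence, the bound of Mit'kin \cite{Mit} and Heath-Brown \cite{HB} for zeros of the truncated logarithm. We combine their use of Stepanov's method with the $p$-jet spaces of Buium \cite{Bui}.

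Thirdly, different primes must impose nearly independent conditions. This is where twins enter.

\subsection{Elliptic curves}
Our theorems do not cover elliptic curves of rank greater than one, where the Wieferich problem remains. We can however settle the two questions posed in \cite{BLRN}.

\begin{theorem}\label{thm:example}
On the elliptic curve $E\colon y^2+8xy+10y=x^3$ over $\Q$, the point $P=(-2,2)$ has infinite order, and $y(nP)$ is a sum of two squares for every odd $n$.
\end{theorem}

So infinitely many points can have this property, as asked in \cite[Question~1.4]{BLRN}, and the bound $o(B)$ proposed in \cite[Question~5.2]{BLRN} can fail. The example uses the general Weierstrass equations allowed there. It says nothing about equations $y^2=x^3+ax+b$.

\subsection*{Outline of the paper}
We study $A(k)$ modulo $p$ in \S\ref{sec:p} and modulo $p^2$ in \S\ref{sec:p2}. The sieve is carried out in \S\ref{sec:sieve} and applied in \S\ref{sec:app}. In \S\ref{sec:twins} we prove Theorem~\ref{thm:twins}.

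\subsection{Notation and conventions}
Fix $k\subset\C$ and put $\Gamma=A(k)$. All data over $k$ are spread out away from a finite set of places, which we enlarge freely. A \emph{prime} $v$ is an unramified place of degree one outside this set. Its residue field is $\F_p$ with $p=p_v$, and $\OO_v=\Z_p$. Let $\Gamma(v)$ and $\Gamma_v$ be the kernel and image of $\Gamma\to A(\F_p)$, and set
\[
I_v=[A(\F_p):\Gamma_v],\qquad H_{v,w}=\Gamma/(\Gamma(v)+\Gamma(w)).
\]
For a function $F$ on $\Gamma$ which is periodic modulo a subgroup of finite index, $\E F$ denotes its mean. For a character $\xi$ of finite order we put $\widehat F(\xi)=\E(F\bar\xi)$. Implied constants depend only on the data fixed over $k$.

Since $A$ is geometrically simple, every non-zero effective divisor on it is ample. For the same reason, every proper closed subset has finitely many rational points \cite{Fal}.

\section{Reduction modulo \texorpdfstring{$p$}{p}}\label{sec:p}

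Assume that $r\geq1$. For elliptic curves the next lemma follows from the height argument of Gupta and Murty \cite{GM}. In higher dimension we use an interpolation determinant, as Waldschmidt \cite{Wal} does at a single prime.

\begin{lemma}\label{lem:det}
Let $\Lambda\subset\Gamma$ have finite index $i$, and let $Y\geq1$. The number of primes at which the reduction of $\Lambda$ has at most $Y$ elements is $O(Y^{1/g}(iY)^{2/r})$.
\end{lemma}

\begin{proof}
Embed $A$ in projective space. Let $n\geq1$ be minimal such that the space of forms of degree $n$ on $A$ has dimension $M\geq2Y$. Then $M\asymp n^g\asymp Y$.

For a simple abelian variety, the zero estimate \cite[Thm.~2.1]{Phi} reads as follows. There is a constant $c$ such that, if $T\subset A(\C)$ is a finite set with $0\in T$ and $|T|>cn^g$, then a form of degree $n$ vanishing on the $g$-fold sumset of $T$ vanishes on $A$. By pigeonholing the points of a ball into cosets of $\Lambda$ and taking differences, we find such a set $T\subset\Lambda$ of points of height $O((iY)^{2/r})$. Hence there are points $P_1,\dots,P_M\in\Lambda$ of height $O((iY)^{2/r})$, and monomials $m_1,\dots,m_M$ of degree $n$, with $\Delta=\det(m_a(P_b))\neq0$.

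At each place $u$, scale the coordinates of every $P_b$ to have maximum norm one. Then $|\Delta|_u\leq1$ at finite places and $|\Delta|_u\leq M!$ at infinite places. At a prime $v$ counted in the lemma, the reduced matrix has rank at most $Y\leq M/2$, so $v(\Delta)\geq M/2$. The product formula gives
\[
M\sum_v\log p_v\ll Mn(iY)^{2/r}+\log M!.
\]
Since $\log M\ll n\ll Y^{1/g}$, the lemma follows.
\end{proof}

\begin{corollary}\label{cor:index}
Let $0<\eps<1$ and $Z,h\geq1$.
\begin{enumerate}
\item There are $O(Z^{(g-\eps)(1/g+2/r)})$ primes $v$ with $p_v\leq Z$ and $I_v>Z^\eps$.
\item If $p_v\leq Z$, there are $O(Z^{1+4g/r}h^{-1/g})$ primes $w$ with $p_w\leq Z$ and $|H_{v,w}|\geq h$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), take $\Lambda=\Gamma$ and $Y\asymp Z^{g-\eps}$. For (2), take $\Lambda=\Gamma(v)$. This has index $O(Z^g)$, and its reduction at $w$ has order $|\Gamma_w|/|H_{v,w}|\ll Z^g/h$.
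\end{proof}

Part (2) is too weak for our purposes when $h$ is close to $Z^g$. The following property fills the gap. Its name is borrowed from the elliptic twins of Kowalski \cite{Kow}.

\begin{definition}\label{def:twins}
Put $\gamma=1/(32g)$. Two primes $v,w$ are \emph{$Z$-twins} if $p_v,p_w\leq Z$, $p_v\neq p_w$ and $|H_{v,w}|>Z^{g-\gamma}$. We say that $A$ has \emph{few twins} if $O(Z^{1-\gamma})$ primes have a $Z$-twin.
\end{definition}

\section{Reduction modulo \texorpdfstring{$p^2$}{p2}}\label{sec:p2}

Let $U\subset A$ be an affine open subset, and let $f\in\OO(U)$ have as its zero scheme a non-empty smooth divisor $D\subset U$. Our aim is the following.

\begin{proposition}\label{prop:Teich}
Let $v$ be a prime, and let $\Sigma\subset A(\Z/p^2\Z)$ be a subgroup which maps isomorphically onto $A(\F_p)$. Then
\[
\#(\Sigma\cap D(\Z/p^2\Z))\ll p^{g-4/3}.
\]
\end{proposition}

Let $\omega_1,\dots,\omega_g$ be a basis of the invariant $1$-forms, with dual basis $\partial_1,\dots,\partial_g$. Simplicity has two consequences over $\C$.
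\begin{enumerate}
\item[(S1)] The $\omega_i$ are linearly independent on every curve in $A$, since the curve generates $A$.
\item[(S2)] The $\partial_if$ are linearly independent on every component of $D$, since the closure of the component has finite stabiliser.
\end{enumerate}

\subsection{A lift of Frobenius}
The complement of $U$ is an ample divisor $\Theta$. Let $A_0$ and $U_0$ denote the reductions modulo $v$.

\begin{lemma}\label{lem:lift}
There is a lift $\Phi$ of the Frobenius of $U_0$ to $U_{\Z/p^2\Z}$ such that the function $\theta=(\Phi^*f-f^p)/p$ and the forms $\zeta_i=\Phi^*\omega_i/p$ on $U_0$ satisfy the following.
\begin{enumerate}
\item $\theta$ vanishes at the reduction of every point of $\Sigma\cap D(\Z/p^2\Z)$.
\item Along $\Theta$, the poles of $\theta$ have order $O(p)$ and those of $\zeta_i$ have order at most $2$.
\item $d\theta=\sum_i(\partial_if)^p\zeta_i-f^{p-1}df$, and the Cartier operator sends $\zeta_i$ to $\omega_i$.
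\end{enumerate}
\end{lemma}

\begin{proof}
Part (3) holds for any lift. The formula follows from $df=\sum(\partial_if)\omega_i$, and $\Phi^*/p$ induces the inverse Cartier operator \cite[\S2]{DI}.

Let $J$ be the Greenberg transform of $A_{\Z/p^2\Z}$ (see \cite[\S1]{Bui}). This is the smooth commutative group over $\F_p$ with $J(R)=A(\mathbb W_2(R))$, where $\mathbb W_2$ denotes Witt vectors of length two. It is an extension of $A_0$ by $V=\mathbb G_a^g$, and $J(\F_p)=A(\Z/p^2\Z)$.

A section of $J$ over an affine open subset of $A_0$ is a ring homomorphism $u\mapsto(\bar u,\delta u)$ into Witt vectors. Equivalently it is a lift of Frobenius $u\mapsto u^p+p\,\delta u$. Adding a section $(b_i)$ of $V$ has the effect
\begin{equation}\label{eqn:change}
\delta u\mapsto\delta u+\sum_i(\partial_iu)^pb_i,\qquad\zeta_i\mapsto\zeta_i+db_i.
\end{equation}

Write $\mathrm F$ for the Frobenius endomorphism, and let $\lambda\colon J\to J'=J/\Sigma$ be the quotient map. As $\mathrm F-1$ kills $\Sigma$, we have $\mathrm F-1=\mu\lambda$ for a homomorphism $\mu\colon J'\to J$. Then $\lambda\mu=\mathrm F-1$ on $J'$, and so
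\begin{equation}\label{eqn:mu}
\mu(J'(\F_p))\subset\ker\lambda=\Sigma.
\end{equation}
The preimage of $A(\F_p)$ in $J$ is $V\times\Sigma$. Hence the composite $J'\to J\to A_0$ makes $J'$ an extension of $A_0$ by $\lambda(V)\cong V$. On this subgroup $\mu$ is the map $(b_i)\mapsto(b_i^p-b_i)$.

Since $H^1(A_0,\OO(\Theta))=0$, the $V$-torsor $J'$ has a section $s$ over $U_0$ which, near each point of $A_0$, differs from a regular section by some $(b_i)\in\OO(\Theta)^g$. Let $\Phi$ correspond to the section $\mu s$ of $J$.

For $\bar x\in U(\F_p)$, the point $x=\mu s(\bar x)$ is the unique point of $\Sigma$ above $\bar x$, by \eqref{eqn:mu}. The value $f(x)$ is the Witt vector $(f(\bar x),\theta(\bar x))$. This proves (1).

Near a point of $\Theta$, the lift $\Phi$ differs from a regular lift $\Phi'$ by $(b_i^p-b_i)$. So \eqref{eqn:change} gives
\[
\zeta_i=\zeta_i'-db_i,\qquad\theta=\theta'+\sum_i(\partial_if)^p(b_i^p-b_i).
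\]
Here $\zeta_i'$ is regular. Writing $f=u/t$ with $u,t$ regular and $t$ a fixed power of a local equation of $\Theta$, we have $\theta'=(t^p\delta'u-u^p\delta't)/t^{2p}$. This proves (2).
\end{proof}

\subsection{Stepanov's method}
Let $Y\subset\A^N_{\F_p}$ be a smooth geometrically irreducible closed curve of degree $O(1)$. Let $L(n)\subset\OO(Y)$ be the image of the polynomials of degree at most $n$. Thus $n<\dim L(n)\ll n$ for $n\geq1$, and a non-zero element of $L(n)$ has $O(n)$ zeros, counted with multiplicity. Let $\partial$ be a nowhere vanishing vector field on $Y$ with $\partial L(n)\subset L(n+O(1))$.

\begin{lemma}\label{lem:Stepanov}
Let $\theta\in L(O(p))$ satisfy $\partial\theta=\sum_{i=1}^g\lambda_i^pz_i$, with $\lambda_i,z_i\in L(O(1))$. Assume that the $\lambda_i$ are not all zero, and that the $z_i$ are linearly independent over $\bar\F_p$ modulo $\partial(\bar\F_p(Y))$. Then $\theta$ has $O(p^{2/3})$ zeros in $Y(\F_p)$.
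\end{lemma}

\begin{proof}
We may assume that $p$ is large and that $Y$ has a rational point $x_0$. Consider the domain $\mathcal R=\OO(Y)\otimes\OO(Y)$ and its element $z=\sum z_i\otimes\lambda_i$. Define a homomorphism and a derivation on $\mathcal R[T]$ by
\[
\ev((a\otimes b)T^j)=ab^p\theta^j,\qquad\mathcal D=\partial\otimes1+z\frac{\partial}{\partial T}.
\]
Then $\ev\circ\mathcal D=\partial\circ\ev$. Put $n=\lfloor c_2p^{1/3}\rfloor$ and $M=\lfloor c_1n^2\rfloor$, for small constants $c_1,c_2>0$.

The polynomials $\Psi\in\mathcal R[T]$ of degree less than $n$ with coefficients in $L(M)\otimes L(n)$ form a space of dimension at least $Mn^2$. For $j<M$, the coefficients of $\mathcal D^j\Psi$ lie in $L(O(M))\otimes L(O(n))$, because the second factor changes only when the degree in $T$ drops. We require the constant coefficient of $\mathcal D^j\Psi$ to vanish on the diagonal of $Y\times Y$ for all $j<M$. This imposes $O(M^2)$ linear conditions, so there is a solution $\Psi\neq0$ if $c_1$ is small.

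At a zero $x\in Y(\F_p)$ of $\theta$ we have $b(x)^p=b(x)$ for all $b$. Hence $\partial^j(\ev\Psi)(x)=0$ for $j<M$. As $M<p$, the function $\ev\Psi\in L(O(pn))$ vanishes to order at least $M$ at $x$. Provided that $\ev\Psi\neq0$, there are therefore $O(pn/M)=O(p^{2/3})$ such zeros.

It remains to show that $\ev\Psi\neq0$. Let $\mathcal K$ be the fraction field of $\mathcal R$. Specialising the second factor to a general point of $Y(\bar\F_p)$, we see from the hypotheses that $z\notin\mathcal D\mathcal K$. So for $1\leq e<p$ and $u\in\mathcal K$, the polynomial
\[
\mathcal D(T^e+uT^{e-1}+\cdots)=(ez+\mathcal Du)T^{e-1}+\cdots
\]
has degree exactly $e-1$. Let $d=\deg\Psi$. It follows that the $\mathcal K$-span of the $\mathcal D^j\Psi$, which is stable under $\mathcal D$, contains all polynomials of degree at most $d$. Hence $\Psi,\mathcal D\Psi,\dots,\mathcal D^d\Psi$ are linearly independent. The determinant $\Delta$ of their coefficients is a non-zero element of $L(O(nM))\otimes\OO(Y)$.

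If $\ev\Psi=0$, then $\ev$ of this coefficient matrix kills $(1,\theta,\dots,\theta^d)$, so $\ev\Delta=0$. We rule this out as in \cite{Bom}. Write $\Delta=\sum a_j\otimes b_j$, with $0\neq a_j\in L(O(nM))$ and with the $b_j$ of distinct orders at $x_0$. If $c_2$ is small, each $a_j$ has order less than $p$ at $x_0$. The terms $a_jb_j^p$ then have distinct orders, so $\ev\Delta\neq0$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:Teich}}
Removing a nowhere dense closed subset of $D$ changes the count by $O(p^{g-2})$. We may thus shrink $U$ so that there is a smooth morphism $D\to\A^{g-2}$, and a nowhere vanishing vector field $\partial$ tangent to its fibres. By (S1) we may also assume that the Wronskian $\det(\partial^j(\omega_i(\partial)))_{1\leq i\leq g,\,0\leq j<g}$ is a unit on $D$. After spreading out, the $\omega_i$ are then linearly independent on each geometric component of each fibre modulo $v$.

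Embed $U$ in affine space using generators of the graded ring $\bigoplus_nH^0(A,\OO(n\Theta))$, whose formation commutes with reduction. A function on $U_0$ with poles of order at most $n$ along $\Theta$ is then given by a polynomial of degree at most $n$. The set $D(\F_p)$ is covered by $O(p^{g-2})$ geometrically irreducible components $Y$ of fibres, each of degree $O(1)$.

Take $\theta$ and $\zeta_i$ from Lemma~\ref{lem:lift}. On $Y$ we have $\partial\theta=\sum\lambda_i^pz_i$, where $\lambda_i=\partial_if$ and $z_i=\zeta_i(\partial)$. The $\lambda_i$ have no common zero, since $D$ is smooth. If $\sum c_i\zeta_i$ is exact on $Y_{\bar\F_p}$, then the Cartier operator gives $\sum c_i^{1/p}\omega_i=0$ there, so all $c_i$ vanish. Hence Lemma~\ref{lem:Stepanov} applies, and $\theta$ has $O(p^{g-2+2/3})$ zeros in $D(\F_p)$. We conclude by Lemma~\ref{lem:lift}(1). \qed

\subsection{Transversality}
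Let $e_v\colon\Gamma\to\{0,1\}$ be the indicator function of the points which reduce into $D(\Z/p^2\Z)$.

\begin{corollary}\label{cor:transversal}
If $I_v<p$, then $\E e_v\ll I_vp^{-4/3}$.
\end{corollary}

\begin{proof}
Let $\widetilde\Gamma$ be the image of $\Gamma$ in $A(\Z/p^2\Z)$. Recall that $|\Gamma_v|\gg p^g/I_v$.

Suppose first that $\widetilde\Gamma\to\Gamma_v$ is injective. As $I_v<p$, the group $\Gamma_v$ contains the Sylow $p$-subgroup of $A(\F_p)$. So the sum $\Sigma$ of $\widetilde\Gamma$ and the prime-to-$p$ part of $A(\Z/p^2\Z)$ maps isomorphically onto $A(\F_p)$. Now apply Proposition~\ref{prop:Teich}.

Otherwise the kernel contains a non-zero element, which we view as an invariant vector field $\tau$ on $A_0$. Property (S2) persists modulo almost all primes, so $\tau f$ has $O(p^{g-2})$ zeros in $D(\F_p)$. Above any other point $\bar x\in D(\F_p)$ we have $f(x+t\tau)=f(x)+pt\,(\tau f)(\bar x)$ for $t\in\F_p$. Thus a proportion $1/p$ of the points of $\widetilde\Gamma$ above $\bar x$ lie on $D$. This gives $\E e_v\ll p^{g-2}/|\Gamma_v|\ll I_vp^{-2}$.
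\end{proof}

\section{The sieve}\label{sec:sieve}

\subsection{Obstructions}

\begin{definition}
An \emph{obstruction} consists of $U,f,D$ as in \S\ref{sec:p2}, a torsor $D'\to D$ under a finite group $G$, and a conjugation-invariant subset $C\subset G$. A point $P\in\Gamma$ is \emph{obstructed at $v$} if $P\in U(\OO_v)$, $v(f(P))=1$, and the Frobenius class of the reduction of $P$ lies in $C$.

The obstruction is \emph{non-trivial} if $C$ meets the monodromy group of some connected component of $D$. It is \emph{clean} if $H^i_c(D'(\C),\mathcal L)=0$ for all $i>g-1$ and all non-trivial rank one local systems $\mathcal L$ of finite order on $A(\C)$.
\end{definition}

Obstructions can be pulled back along the maps $\phi_{m,Q}$.

\begin{lemma}\label{lem:clean}
Given an obstruction, there is $m_0\geq1$ such that its pull-back along $\phi_{m,Q}$ is clean whenever $m_0\mid m$.
\end{lemma}

\begin{proof}
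We use generic vanishing \cite[Thm.~1.2]{KW}. For a constructible sheaf $\mathcal F$ on a simple complex abelian variety, it says that $H^i(A,\mathcal F\otimes\mathcal L)=0$ for $i>\dim\operatorname{Supp}\mathcal F$ and all but finitely many rank one local systems $\mathcal L$. Apply this to the direct image with compact supports of the constant sheaf on $D'(\C)$. Let $m_0$ kill all the exceptional systems of finite order. Then
\[
H^i_c(\phi_{m,Q}^*D',\mathcal L)=\bigoplus_{\mathcal M^{\otimes m}\cong\mathcal L}H^i_c(D',\mathcal M).
\]
If $\mathcal L$ is non-trivial and of finite order, then no $\mathcal M$ in this sum is exceptional.
\end{proof}

The main result of this section is the following.

\begin{proposition}\label{prop:sieve}
Fix a clean non-trivial obstruction, and let $T$ be the set of points of $\Gamma$ which are obstructed at no prime.
\begin{enumerate}
\item If $r\geq6g^2$, then $T$ is nowhere dense.
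\item If $r\geq2^{10}g^3$ and $A$ has few twins, then $T$ is sparse.
\end{enumerate}
\end{proposition}

\subsection{Character sums}
Let $F_v\colon A(\F_p)\to\{0,1\}$ be the indicator function of the points of $D(\F_p)$ with Frobenius class in $C$. Let $\mu_v$ be its mean on $A(\F_p)$. A point $P\in\Gamma$ is obstructed at $v$ exactly when $F_v(P)=1$ and $e_v(P)=0$.

\begin{lemma}\label{lem:density}
There is a set $\mathcal P$ of primes, of positive natural density, on which $\mu_v\asymp1/p$.
\end{lemma}

\begin{proof}
The upper bound is clear. Choose a component $D_1$ of $D$, and a component $D_1'$ of $D'$ above it, such that $\Gal(D_1'/D_1)$ contains some $\sigma\in C$. Extend the action of $\sigma$ on the field of constants of $D_1'$ to a Galois closure of that field over $k$. Let $\mathcal P$ consist of the primes whose Frobenius is conjugate to this extension. For $v\in\mathcal P$, the reduction of $D_1$ has a geometrically irreducible component on which $\sigma$ lies in the Frobenius coset of the geometric monodromy group. By the Lang--Weil estimate for the twist by $\sigma$, this component has $\gg p^{g-1}$ points with Frobenius conjugate to $\sigma$.
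\end{proof}

\begin{lemma}\label{lem:Weil}
For every non-trivial character $\psi$ of $A(\F_p)$ we have
\[
\sum_{x\in A(\F_p)}F_v(x)\psi(x)\ll p^{(g-1)/2}.
\]
\end{lemma}

\begin{proof}
Choose a smooth compactification of $D'$, with strict normal crossings boundary, to which $D'\to A$ extends, and spread it out. The Lang isogeny gives a rank one $\ell$-adic local system $\mathcal L$ on $A_0$ with trace function $\psi$. It has finite order and is geometrically non-trivial. It extends to the abelian scheme over the strict henselisation of $\OO_v$. It stays non-trivial on the geometric generic fibre, because specialisation of fundamental groups is surjective.

Apply smooth and proper base change to the compactification and to the intersections of its boundary components. This identifies $H^i_c(D'_{\bar\F_p},\mathcal L)$ with the corresponding group over $\C$. These groups vanish for $i>g-1$ by cleanness, and for $i<g-1$ because $D'$ is smooth and affine. The remaining group has dimension $|\chi(D'(\C))|=O(1)$.

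The indicator function of $C$ is a fixed linear combination of irreducible characters of $G$. The associated local systems on $D$ are direct summands of the direct image of the constant sheaf on $D'$. The lemma now follows from the trace formula and Deligne's bound \cite[Thm.~3.3.1]{Del}.
\end{proof}

View $F_v^0=F_v-\mu_v$ as a function on $\Gamma$. Its Fourier transform is supported on the characters trivial on $\Gamma(v)$. Each of these has $I_v$ extensions to $A(\F_p)$, so
\begin{equation}\label{eqn:Fourier}
\widehat{F_v^0}(\xi)\ll I_vp^{-(g+1)/2}\qquad\text{for all }\xi.
\end{equation}

\subsection{Proof of Proposition~\ref{prop:sieve}(1)}
As $r\geq6g^2$, we can choose $\eps$ with $2g^2/(r+2g)<\eps<1/3$. The exponent in Corollary~\ref{cor:index}(1) is then less than $1$. So there are infinitely many $v\in\mathcal P$ with $I_v\ll p^\eps$.

Let $\mathcal C$ be a coset of index $n$. For such $v$, \eqref{eqn:Fourier} and Corollary~\ref{cor:transversal} give
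\[
\E(1_{\mathcal C}F_v)-\E e_v\geq\mu_v/n-O(p^{\eps-4/3}).
\]
This is positive for large $p$, so some point of $\mathcal C$ is obstructed at $v$. Being obstructed at $v$ depends only on the reduction modulo $p^2$. Hence $\mathcal C$ contains a coset of obstructed points. \qed

\subsection{Proof of Proposition~\ref{prop:sieve}(2)}
Put $\eps=\gamma/8$ and $\eta=\eps/(2g+2)$. The rank hypothesis says that $4g^2/r\leq\eps$.

For large $Z$, consider the $v\in\mathcal P$ with $Z^{1-\eta}<p_v\leq Z$. Discard those which have a $Z$-twin or satisfy $I_v>Z^\eps$. There are $O(Z^{1-\eps/(2g)})$ of these, by hypothesis and Corollary~\ref{cor:index}(1), so they contribute $o(1)$ to $\sum1/p_v$. Of the remaining primes keep one above each rational prime, and call the resulting set $\mathcal B_Z$. Then
\[
\lambda_Z:=\sum_{v\in\mathcal B_Z}\mu_v\asymp1.
\]
Define the sieve weight
\[
W_Z=\Bigl(1-\frac{S}{1+\lambda_Z}\Bigr)^2,\qquad S=\sum_{v\in\mathcal B_Z}F_v.
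\]

\begin{lemma}\label{lem:weight}
Uniformly in $\xi$, we have $\widehat{W_Z}(\xi)=(1+\lambda_Z)^{-1}1_{\xi=1}+O(Z^{-\eps})$.
\end{lemma}

\begin{proof}
By \eqref{eqn:Fourier}, for $v\in\mathcal B_Z$ the Fourier coefficients of $F_v^0$ are $O(\kappa)$, where $\kappa=Z^{5\eps/4-(g+1)/2}$. As $g\geq2$ we have $Z\kappa\leq Z^{-1/4}$. Hence $\widehat S(\xi)=\lambda_Z1_{\xi=1}+O(Z^{-1/4})$.

There are at most $|H_{v,w}|$ ways to write $\xi$ as the product of a character trivial on $\Gamma(v)$ and one trivial on $\Gamma(w)$. So $\widehat{F_v^0F_w^0}(\xi)\ll\kappa^2|H_{v,w}|$. For distinct $v,w\in\mathcal B_Z$ we have $|H_{v,w}|\leq Z^{g-\gamma}$. Corollary~\ref{cor:index}(2) and a dyadic decomposition give
\[
\sum_{w\in\mathcal B_Z\setminus\{v\}}|H_{v,w}|\ll Z^{1+\eps/2}Z^{(g-\gamma)(1-1/g)}\leq Z^{g-7\eps/2}.
\]
Therefore $\sum_{v\neq w}\widehat{F_v^0F_w^0}(\xi)\ll\kappa^2Z^{g+1-7\eps/2}=Z^{-\eps}$. Now write $S^2=S+\sum_{v\neq w}F_vF_w$ and substitute $F_v=\mu_v+F_v^0$. We obtain
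\[
\widehat{S^2}(\xi)=(\lambda_Z+\lambda_Z^2)1_{\xi=1}+O(Z^{-\eps}),
\]
and the lemma follows on expanding $W_Z$.
\end{proof}

Put $c=2g+3$. For large $Z$, the weight $W_Z$ is a linear combination of at most $Z^c$ characters, each of order at most $Z^c$. The coefficients have modulus at most $\E W_Z\leq1$. Set
\[
Z_1=\exp(\sqrt{\log B}),\qquad Z_{j+1}=Z_j^{4c/\eps},
\]
and let $J$ be maximal with $Z_J\leq B^{1/(100c)}$. Then $J\asymp\log\log B$. Write $W_j=W_{Z_j}$. Since $\prod_{i<j}Z_i^c\leq Z_j^{\eps/2}$, expanding $W_1\cdots W_{j-1}$ into characters and applying Lemma~\ref{lem:weight} yields
\[
\E(W_1\cdots W_j)=(1+\lambda_{Z_j})^{-1}\E(W_1\cdots W_{j-1})+O(Z_j^{-\eps/2}).
\]
It follows that $\E(W_1\cdots W_J)\ll(\log B)^{-\omega}$ for some $\omega>0$.

Let $P\in T$. Either $e_v(P)=1$ for some $v\in\mathcal B:=\bigcup_{j\leq J}\mathcal B_{Z_j}$, or $F_v(P)=0$ for all such $v$. Thus
\[
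1_T\leq W_1\cdots W_J+\sum_{v\in\mathcal B}e_v.
\]
By Corollary~\ref{cor:transversal}, the last sum has mean $O(Z_1^{-1/4})$. So the right-hand side has mean $O((\log B)^{-\omega})$.

It remains to pass from means to points of bounded height. A non-trivial character of order $n$ sums to $O(nB^{(r-1)/2})$ over $\{\hh\leq B\}$. To see this, sum along lines parallel to a basis vector of a fixed free part of $\Gamma$ on which the character is non-trivial. If there is no such vector, sum over the torsion subgroup instead. The right-hand side above is a sum of $O(Z_J^{2c})$ characters of order $O(Z_J^{2c})$, with coefficients of modulus at most $1$. The non-trivial ones therefore contribute $O(B^{r/2-1/4})$, and $T$ is sparse. \qed

\section{Examples and applications}\label{sec:app}

In the proofs below we construct finitely many obstructions, and take $m$ divisible by all the integers $m_0$ of Lemma~\ref{lem:clean}. The map $\phi_{m,Q}\colon\Gamma\to Q+m\Gamma$ has finite fibres, sends cosets to cosets, and satisfies $\hh(x)\ll1+\hh(\phi_{m,Q}(x))$. So Proposition~\ref{prop:sieve} applies to the unobstructed points of $Q+m\Gamma$ whenever the pull-back of an obstruction along $\phi_{m,Q}$ is non-trivial.

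\subsection{Proof of Theorem~\ref{thm:Brauer}}
Let $n$ be the order of $b$. For each prime divisor along which $b$ ramifies, choose $U,f,D$ with $D$ open in that divisor and $b\in\Br(U\setminus D)$. The residue of $b$ is a torsor $D'\to D$ under $G=\frac1n\Z/\Z$. Take $C=G\setminus\{0\}$.

Suppose that $P$ is obstructed at $v$. By the functoriality of residues \cite[Thm.~3.7.5]{CTS}, the local invariant of $b(P)$ at $v$ is, up to sign, $v(f(P))$ times the Frobenius element in $G$. Hence $b(P)\neq0$. Residues commute with \'etale pull-back. So if $\phi_{m,Q}^*b$ is ramified, one of our obstructions has non-trivial pull-back, and (2) follows.

If $b'=\phi_{m,Q}^*b$ is unramified, then $b'\in\Br A$ by purity. We argue as in \cite[Lem.~5.4]{BLRN}. The evaluation map of $b'$ on $A(k_u)$ is zero for almost all places $u$, and locally constant for all $u$ \cite[Prop.~13.3.1]{CTS}. By compactness it is invariant under an open subgroup of finite index. The Hasse principle for $\Br k$ shows that $A(k)_{b'}$ is a finite union of cosets. Since $b$ is undefined at only finitely many rational points, this gives (1). \qed

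\subsection{Proof of Theorem~\ref{thm:conic}}
Let $b$ be the class of the generic fibre. Then $\pi(X(k))$ and $A(k)_b$ differ by a finite set. Let $X'$ be the pull-back of $X$ along some $\phi_{m,Q}$, and let $b'=\phi_{m,Q}^*b$. As $X'$ is regular, its fibre over a point of codimension one is split exactly when $b'$ is unramified there.

Suppose that $b'$ is unramified. It vanishes on $X'$, so $X'(k)\neq\emptyset$ implies $A(k)_{b'}\neq\emptyset$. Conversely, if $A(k)_{b'}$ is non-empty then it contains a coset, so some smooth fibre of $X'$ has a rational point. Hence the condition in (1) forces $A(k)_b$ to contain all but finitely many points of a coset. If that condition fails, every union of cosets in Theorem~\ref{thm:Brauer}(1) is empty. A coset of index $n$ has density $1/n$, so the result follows from Theorems~\ref{thm:Brauer} and~\ref{thm:twins}. \qed

\subsection{Proof of Theorem~\ref{thm:fibration}}
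Only finitely many fibres in codimension one fail to be pseudo-split. For each, choose $U,f,D$ with $D$ open in the corresponding divisor. Let $Z\subset\pi^{-1}(D)$ be the locus where $d(f\circ\pi)=0$, and put $X^\circ=\pi^{-1}(D)\setminus Z$.

After shrinking $U$, the morphism $X^\circ\to D$ is smooth, and the geometric components of its fibres form a finite \'etale cover of $D$. Over the generic point of $D$, these are the components of multiplicity one. Let $D'$ be the associated torsor under a symmetric group, and let $C$ be the set of permutations without fixed points. (If $X^\circ$ is empty, then $C=G=\{1\}$.) The hypothesis of the theorem says that one of these obstructions has non-trivial pull-back.

It remains to show that the fibre over a point $P$ obstructed at $v$ has no $k_v$-point. We follow the idea of \cite[\S2]{LS}. Such a point extends to $x\in X(\OO_v)$. Its reduction is not in $X^\circ$, since otherwise Frobenius would fix the component containing it. So the reduction lies in $Z$. We may assume that $Z$ is stratified by subschemes which are smooth over $\OO_v$. Then $x\equiv z\bmod p$ for some $z\in Z(\OO_v)$. Both $f\circ\pi$ and its differential vanish at $z$, so $f(P)\equiv0\bmod p^2$. This is a contradiction. \qed

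\subsection{Proof of Theorem~\ref{thm:norm}}
Replacing $f$ by $1/f$ if necessary, we may choose $U$ on which $f$ cuts out a smooth open subset $D$ of the given normal divisor. Let $\widetilde L$ be the Galois closure of $L/k$. Put $G=\Gal(\widetilde L/k)$ and $D'=D_{\widetilde L}$. Let $C$ consist of the elements of prime power order which fix no $k$-embedding of $L$ in $\widetilde L$. This set is non-empty by the theorem of Fein, Kantor and Schacher \cite{FKS}.

If $P$ is obstructed at $v$, then $v(f(P))=1$, while the residue degrees of $L$ above $v$ have a common prime factor. So $f(P)$ is not a norm. The preimage of the given divisor under any $\phi_{m,Q}$ is normal. It is also geometrically connected, being ample with $g\geq2$, and hence is geometrically integral. Every pull-back of our obstruction therefore has monodromy group $G$, and is non-trivial. We conclude by Theorem~\ref{thm:twins} and Proposition~\ref{prop:sieve}. \qed

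\subsection{Proof of Theorem~\ref{thm:example}}
The discriminant of $E$ is $2^45^311^2$, so the torsion subgroup of $E(\Q)$ injects into $E(\F_3)$, which has order at most $7$. The points $(0,0)$ and $(-1,-1)$ have orders $3$ and $2$, so they generate the torsion subgroup. Its non-zero points have $x\in\{0,-1,10\}$. Hence $P$ has infinite order.

The curve can be written as $(y+4x+5)^2=(x+1)(x^2+15x+25)$. So $x+1$ induces a homomorphism $E(\Q)\to\Q^\times/\Q^{\times2}$, which sends $P$ to $-1$. For odd $n$ we thus have $nP=(-1-t^2,y)$ with $t\in\Q^\times$. The equation of $E$ becomes $y^2+(2-8t^2)y+(1+t^2)^3=0$. Using $(1+t^2)^3=(1-3t^2)^2+t^2(3-t^2)^2$, we rewrite it as
\[
2y=\Bigl(\frac{y+1-3t^2}{t}\Bigr)^2+(3-t^2)^2.
\]
Since $2$ is a sum of two squares, so is $y$. \qed

\section{Applicability}\label{sec:twins}

We now prove Theorem~\ref{thm:twins}. In both cases a CM field $K$ acts on $A$ over $k$, with $K=\Q(\mu_\ell)$ in case (b). An isogeny $\beta\colon A'\to A$ gives $|H_{v,w}|\leq[\Gamma:\beta A'(k)]\,|H'_{v,w}|$. So we may assume that $\OO_K\subset\End A$, provided that we count all pairs with
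\begin{equation}\label{eqn:pair}
p_v,p_w\leq Z,\qquad p_v\neq p_w,\qquad|H_{v,w}|\gg Z^{g-\gamma}.
\end{equation}
Throughout, $Z$ is large. Estimates for elements of $K$ are meant in every complex embedding.

\subsection{A ratio of small height}
Put $d=2g/[K:\Q]$. The Frobenius endomorphism $\alpha_v$ has a characteristic polynomial of degree $d$ over $\OO_K$, which can be computed on any Tate module or on the Dieudonn\'e module. Put
\[
\nu_v=\det\nolimits_K(1-\alpha_v),\qquad\chi_v=\det\nolimits_K\alpha_v.
\]
These modules show that the $\OO_K$-module $A(\F_{p_v})$ has Fitting ideal $(\nu_v)$. By the Weil bounds,
\begin{equation}\label{eqn:nu}
\nu_v=(-1)^d\chi_v(1+O(p_v^{-1/2})),\qquad|\chi_v|=p_v^{d/2}.
\end{equation}

Let $(v,w)$ satisfy \eqref{eqn:pair}. The $\OO_K$-module $H_{v,w}$ is a subquotient of the groups of points at both primes. So the ideal $\mathfrak d=(\nu_v,\nu_w)$ has norm $\gg Z^{g-\gamma}$. In particular $p_v,p_w\gg Z^{1-\gamma/g}$. Put
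\[
\rho=\nu_v/\nu_w,\qquad n=\mathrm N(\nu_w\mathfrak d^{-1}).
\]
Then $n\ll Z^\gamma$, $n\rho\in\OO_K$ and $\rho\ll Z^{\gamma/2}$. Hence \emph{there are $O(Z^{5g\gamma})$ possibilities for $(n,\rho)$}. We fix one of them. By \eqref{eqn:nu},
\begin{equation}\label{eqn:approx}
\chi_v/\chi_w=\rho\,(1+O(Z^{-1/2+\gamma})).
\end{equation}

\subsection{Complex multiplication}
Here $d=1$. Write $\alpha=\alpha_v\in\OO_K$ and $p=p_v=\alpha\bar\alpha$. With $c=1-\rho$ we have $\alpha-c=\rho\alpha_w$, and $c\neq0$ because $p_v\neq p_w$.

By \eqref{eqn:approx}, any two conjugates of the algebraic integer $n^2\rho\bar\rho$ differ by $O(Z^{-1/2+4\gamma})$. Such a difference is an algebraic integer all of whose conjugates are smaller than $1$, so it vanishes. Thus $\rho\bar\rho\in\Q$. The element
\[
t:=\bar c\alpha+c\bar\alpha=c\bar c+p-\rho\bar\rho\,p_w
\]
therefore lies in $c\bar c+n^{-2}\Z$, and is $O(Z^{1/2+\gamma})$. This leaves $O(Z^{1/2+3\gamma})$ possibilities for $t$. Fix one which occurs, and put $\tau=t^2/(c\bar c)$.

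We claim that $\tau\notin\Q$. Otherwise $\beta=\bar c\alpha^2/c$ satisfies $\beta+\bar\beta=\tau-2p\in\Q$ and $\beta\bar\beta=p^2$. As $[K:\Q]>2$, two distinct embeddings $\sigma_1,\sigma_2$ of $K$ then agree on $\beta$. The positive integers $n$ and $\mathrm N(nc)\ll Z^{4g\gamma}$ are smaller than $p$, so $c$ is a unit above $p$. Hence $\sigma_1\alpha$ and $\sigma_2\alpha$ have the same valuation at every place of $\bar\Q$ above $p$.

Fix such a place above $v$, and let $\mathcal T$ be the CM type of $A$. Since $k_v=\Q_p$, the set $\mathcal T$ is stable under the decomposition group. The Shimura--Taniyama formula \cite[\S13]{Shi} then says that $\sigma\alpha$ is a non-unit exactly when $\sigma\in\mathcal T$. Consequently
\[
s\sigma_1\in\mathcal T\iff s\sigma_2\in\mathcal T\qquad\text{for all }s\in\Gal(\bar\Q/\Q).
\]
This means that $\mathcal T$ is not primitive, contradicting the simplicity of $A$ \cite[\S8.2]{Shi}. The claim follows.

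Now $\alpha$ lies on the algebraic set
\[
\mathcal Y=\{x\in K\otimes_\Q\C:\bar cx+c\bar x=t,\ x\bar x\in\C\cdot1\},
\]
where the bar acts on the first factor. For each embedding $\sigma$, the linear function $y_\sigma=\sigma(2\bar cx-t)/|\sigma c|$ satisfies $y_\sigma^2=\sigma\tau-4x\bar x$ on $\mathcal Y$. So $\mathcal Y$ has dimension at most one and degree $O(1)$.

Moreover $\mathcal Y$ contains no line. Indeed, choose $\sigma,\sigma'$ with $\sigma\tau\neq\sigma'\tau$. On a line in $\mathcal Y$, the product $(y_\sigma-y_{\sigma'})(y_\sigma+y_{\sigma'})$ would be a non-zero constant. This forces $y_\sigma$, then $x\bar x$, and finally $x$ to be constant.

By Pila's theorem \cite{Pil}, an irreducible affine curve of bounded degree which is not a line has $O_\delta(H^{1/2+\delta})$ integral points of size at most $H$, uniformly in the curve. So there are at most $Z^{1/4+o(1)}$ choices of $\alpha$, each of which determines $p_v$. Altogether the number of primes $v$ is at most
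\[
Z^{5g\gamma+1/2+3\gamma+1/4+o(1)}\leq Z^{61/64+o(1)}\ll Z^{1-\gamma}.
\]
This proves case (a).

\subsection{Superelliptic Jacobians}
Let $N=\deg F$. Write $\sigma_j\in\mathcal G=\Gal(K/\Q)$ for the $j$th power map on $\mu_\ell$, and $\iota=\sigma_{-1}$. The forms $x^{i-1}dx/y^j$ with $1\leq j<\ell$ and $1\leq i\leq\lfloor Nj/\ell\rfloor$ are a basis of the regular differentials. So, with a suitable normalisation of the action of $K$, the embedding $\sigma_j$ has multiplicity $\lfloor Nj/\ell\rfloor$ in the Lie algebra of $A$.

Let $\mathfrak p,\mathfrak q$ be the primes of $K\subset k$ below $v,w$. They have degree one. The kernel of Frobenius has the same Lie algebra as the reduction of $A$, so the Dieudonn\'e module gives
\[
(\chi_v)=\mathfrak p^{\vartheta},\qquad\vartheta=\sum_{j=1}^{\ell-1}\lfloor Nj/\ell\rfloor\sigma_j^{-1}.
\]
For each odd Dirichlet character $\psi$ modulo $\ell$ we have
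\[
\sum_j\lfloor Nj/\ell\rfloor\psi(j)=(N-\bar\psi(N))B_{1,\psi}\neq0,
\]
where $B_{1,\psi}$ is the generalised Bernoulli number (compare \cite{XZ}). Hence there are $\vartheta'\in(1-\iota)\Z[\mathcal G]$ and $e\geq1$ with $\vartheta\vartheta'=e(1-\iota)$.

Write $\mathfrak p\bar{\mathfrak q}\mathfrak c=(u)$, where $\mathfrak c$ belongs to a fixed finite set of integral ideals and $u\ll Z^{2/(\ell-1)}$. The element $(\chi_v/\chi_w)^{\vartheta'}(\bar u/u)^e$ generates the ideal $(\bar{\mathfrak c}/\mathfrak c)^e$ and has absolute value $1$ in every embedding. It therefore lies in a fixed finite set. By \eqref{eqn:approx}, the vector of conjugates of $u/\bar u$ is within $O(Z^{-1/2+\gamma})$ of one of $O(1)$ vectors which depend only on $\rho$.

If $u_1$ and $u_2$ give the same vector, then
\[
u_1\bar u_2-\bar u_1u_2\ll Z^{4/(\ell-1)-1/2+\gamma}=o(1),
\]
because $\ell\geq11$. This algebraic integer must vanish, so $u_1/\bar u_1=u_2/\bar u_2$. There are thus $O(1)$ possibilities for the ideal $\mathfrak p\bar{\mathfrak q}/(\bar{\mathfrak p}\mathfrak q)$. As $p_v\neq p_w$, this ideal determines $\{p_v,p_w\}$. So there are $O(Z^{5g\gamma})$ pairs in all, and this is $O(Z^{1-\gamma})$. This proves case (b). \qed

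\end{document}
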